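\documentclass[11pt,a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{color}
\usepackage{cite,url}
\usepackage{hyperref}

\newtheorem{thml}{Theorem}
\newtheorem{mytheorem}{Theorem}[section]
\newtheorem{mylemma}[mytheorem]{Lemma}
\newtheorem{myproposition}[mytheorem]{Proposition}
\newtheorem{myclaim}[mytheorem]{Claim}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newcommand{\defproblem}[3]{
 \vspace{1mm}
\noindent\fbox{
 \begin{minipage}{0.96\textwidth}
 #1 \\
 {\bf Input:} #2 \\
 {\bf Output:} #3
 \end{minipage}
 }
 \vspace{1mm}
}

\begin{document}

\title[Optimal distance labels]{Localize, Then Refine: Optimal Distance Labels for Euclidean Metrics and General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \textsc{Approximate Distance Labeling} problem asks for a short binary label for each point of a metric space, such that the distance between two points can be estimated from their two labels alone.
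Two basic cases are $n$-point Euclidean metrics of polynomial aspect ratio, with stretch $1+\eps$, and $n$-vertex graphs, with stretch $\cO(\log n)$.
In both cases the best known labels have length of order $\log^2 n$, although a centralized data structure needs only $\cO(\log n)$ bits per point.
We close both gaps.
For Euclidean and $\ell_1$ metrics we obtain labels of $\cO(\eps^{-2}\log n)$ bits, and we also determine the optimal dependency on the aspect ratio.
For all graphs we obtain labels of $\cO(\log n)$ bits with stretch $\cO(\log n)$, which is the best possible stretch for this length.
As an application, we reduce the additive error of distance labels for $\delta$-hyperbolic graphs from $\cO(\delta\log n)$ to $\cO(\delta\log\log n)$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\textbf{Problem considered.}
All metric spaces in this paper are finite. Graphs are connected, undirected and unweighted, and we identify them with their shortest-path metrics. Logarithms are in base two, and $n \ge 2$. We study the following problem, which goes back to Peleg~\cite{Pel}.

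\defproblem{\textsc{Approximate Distance Labeling} with stretch $\alpha \ge 1$}{A metric space $(X,d)$ with at most $n$ points, taken from a fixed class.}{A binary label for each point, s.t. a decoder that reads only the labels of any $u,v \in X$ returns a value $\tilde d$ with $d(u,v) \le \tilde d \le \alpha\, d(u,v)$.}

The decoder is the same for the whole class. It knows the parameters, such as $n$ and $\alpha$, but nothing else about $X$. The \emph{length} of a scheme is the largest number of bits in a label. We say that a metric has \emph{aspect ratio} $\Phi$ if its nonzero distances lie in $[1,\Phi]$. In particular, graphs have aspect ratio $n$.

Distinct points need distinct labels, so the length is at least $\log n-1$. The question that we address is which stretch can be achieved with $\cO(\log n)$ bits, \textit{i.e.}, with labels that fit in a constant number of machine words.

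\medskip
\noindent
\textbf{Related work.}
For Euclidean and $\ell_1$ metrics, the Johnson--Lindenstrauss lemma~\cite{JL} and the sketches of Kushilevitz, Ostrovsky and Rabani~\cite{KOR} give stretch $1+\eps$ with $\cO(\eps^{-2}\log n\log\Phi)$ bits. This is $\cO(\eps^{-2}\log^2 n)$ if $\Phi = n^{\cO(1)}$. That many bits per point are necessary if one must also estimate the distances to $n$ points that the encoder has not seen~\cite{MWY}. When all the points are known, Indyk and Wagner~\cite{IW} proved that the optimal \emph{total} size of a data structure is $\Theta(\eps^{-2}n\log n+n\log\log\Phi)$ bits. Their structure is not a labeling: each point is stored relative to another one, and a query follows chains of such references. Labels of $\cO(\eps^{-2}\log n)$ bits are known for the easier task of estimating squared distances in the unit ball up to an additive error $\eps$~\cite{AK}.

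For general graphs, Thorup and Zwick~\cite{TZ} obtained stretch $2k-1$ with $\cO(n^{1/k}\log^2 n)$ bits, and so, stretch $\cO(\log n)$ with $\cO(\log^2 n)$ bits. Here also a centralized structure does better. The oracle of Mendel and Naor~\cite{MN} has stretch $\cO(\log n)$ and uses $\cO(n)$ words in total, but some vertices may need many words. Elkin, Neiman and Wulff-Nilsen~\cite{ENW} pointed out that all earlier schemes use $\Omega(\log n)$ words per label in the worst case. They went below this barrier, but with a constant number of words their stretch is a power of $n$.

The two bounds of order $\log^2 n$ are those recorded in~\cite[Table 1]{FGK}, and we know of no later improvement. The schemes based on random partitions~\cite{GKL,KP} meet the same obstacle as~\cite{KOR}: they spend $\cO(\log n)$ bits on each of $\log\Phi$ scales.

Our coarse-to-fine decoding has an analogue in a recent paper of Ducoffe~\cite{Duc} on a different problem, that of computing a weighted center in a Gromov hyperbolic graph. There, a crude answer obtained from a tree is first used to confine the solution to a ball. The answer is then refined with threshold tests that only have to be correct inside this ball. The cost of the final search is governed by the growth of balls, rather than by $n$. Labeling schemes are not considered in~\cite{Duc}. We follow its two phases in our application to hyperbolic graphs (Sec.~\ref{hyperbolic}).

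\medskip
\noindent
\textbf{Our contributions.}
Let
\[ \Gamma(n,\Phi) = \log n\cdot\log\Big(2+\frac{\log\Phi}{\log n}\Big). \]
Note that $\Gamma(n,\Phi) = \cO(\log n)$ if $\Phi = n^{\cO(1)}$. Our first main result is tight in all three parameters.

\begin{thml}\label{th:euclid}
Let $1 \le p \le 2$, $0 < \eps \le 1$ and $\Phi \ge 2$. Consider the subsets of $\ell_p$, of any dimension, with at most $n$ points and aspect ratio $\Phi$.
\begin{enumerate}
\item\label{item:euclid-ub} They have a labeling scheme of stretch $1+\eps$ and length $\cO(\eps^{-2}\log n+\Gamma(n,\Phi))$.
\item\label{item:euclid-lb} If $\eps \ge n^{-0.49}$, then every scheme of stretch $1+\eps$ has length $\Omega(\eps^{-2}\log n+\Gamma(n,\Phi))$.
\end{enumerate}
\end{thml}

Thus, for polynomial aspect ratio, the optimal total size from~\cite{IW} can be split evenly among the points. Our second main result applies to every metric space.

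\begin{thml}\label{th:general}
Let $k \ge 1$ be an integer.
\begin{enumerate}
\item\label{item:general-ub} The metrics with at most $n$ points and aspect ratio $\Phi$ have a labeling scheme of stretch $32k$ and length $\cO(n^{1/k}\log n+\Gamma(n,\Phi))$. For graphs, the length is $\cO(n^{1/k}\log n)$.
\item\label{item:general-lb} Every scheme of stretch $k$ for $n$-vertex graphs has length $\Omega(n^{1/(2k)}\log n)$.
\end{enumerate}
\end{thml}

In particular, \emph{every graph has labels of $\cO(\log n)$ bits with stretch $\cO(\log n)$}, and no scheme of this length has stretch $o(\log n)$. More generally, there is a constant $C$ such that, for $C\log n \le L \le n$, the best stretch for graphs with $L$-bit labels is
\[ \Theta\Big(\frac{\log n}{\log(L/\log n)}\Big). \]
For $L \ge C\log^2 n$ the upper bound already follows from~\cite{TZ}, with a better constant. Our contribution is the range below. The lower bounds in both theorems are short, and they rely on known constructions or on standard counting. The upper bounds are compared with earlier ones in Table~\ref{tab:results}.

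\begin{table}[!h]
\centering
\begin{tabular}{|c|c||c|c|c|}
\hline
Class & Stretch & Prior works & \textbf{This work} & \textbf{Ref.} \\
\hline\hline
$\ell_p$, $1 \le p \le 2$ & $1+\eps$ & $\cO(\eps^{-2}\log^2 n)$~\cite{KOR,FGK} & \textcolor{red}{$\cO(\eps^{-2}\log n)$} & Theorem~\ref{th:euclid} \\
\hline
All metrics & $\cO(\log n)$ & $\cO(\log^2 n)$~\cite{TZ} & \textcolor{red}{$\cO(\log n)$} & Theorem~\ref{th:general} \\
\hline
All metrics & $\cO(k)$ & $\cO(n^{1/k}\log^2 n)$~\cite{TZ} & \textcolor{red}{$\cO(n^{1/k}\log n)$} & Theorem~\ref{th:general} \\
\hline
\end{tabular}
\vspace{5pt}
\caption{Length of the labels, in bits, for aspect ratio $n^{\cO(1)}$.}
\label{tab:results}
\vspace{-5mm}
\end{table}

Roughly, suppose that the decoder already knows that $d(u,v) \le 2^i$. It then either estimates the distance, or certifies that $d(u,v) \le 2^{i-1}$ and continues. This test has to be correct only inside a ball. So, we may hope that it costs $v$ about $\log(|B_{2^{i+3}}(v)|/|B_{2^i}(v)|)$ bits, and these costs add up to $\cO(\log n)$. Such telescoping sums are familiar from metric embeddings~\cite{FRT,KLMN}.

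The difficulty is that nearby points can have very different budgets. A point in a dense cluster may have $\cO(1)$ bits to spend at some scale, while $n^{\Omega(1)}$ isolated points lie in its ball. A random sketch that short gives a wrong answer for many of them. We let those points pay: each of them stores a few \emph{proxies}, which are sign vectors tailored to the short sketches around it. Proxies are obtained by a minimax argument, an idea from terminal dimension reduction~\cite{MMMR,NN}, followed by randomized rounding as in~\cite{AK}. Budgets are grouped by powers of two, as in prioritized labelings~\cite{EFN,FGK}. Chaining~\cite{Dud} gives the optimal dependency on $\eps$. For Theorem~\ref{th:general} we also use the random distance functions of Bourgain~\cite{Bou} and Matou\v{s}ek~\cite{Mat}. We measure them in a norm whose threshold tests are differences of two $\ell_1$ distances.

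\medskip
\noindent
Our third contribution concerns the graphs studied in~\cite{Duc}. The $\delta$-hyperbolic graphs have labels of $\cO(\log^2 n)$ bits with additive error $\cO(\delta\log n)$~\cite{GL,CDEHVX}. Gavoille and Ly~\cite{GL} also proved that, for bounded hyperbolicity, polylogarithmic labels force a stretch in $\Omega(\log\log n)$, and so, an additive error in $\Omega(\log\log n)$.

\begin{thml}\label{th:hyp}
Let $\delta \ge 1/2$ and $0 < \eps \le 1$. The $n$-vertex $\delta$-hyperbolic graphs have labels of $\cO(\log n\log(2/\eps))$ bits from which one can compute, for any vertices $u$ and $v$, a value $\tilde d$ such that
\[ d(u,v) \le \tilde d \le (1+\eps)\,d(u,v)+2\delta\log\log n+12\delta. \]
\end{thml}

For $\eps = 1/n$ we get an additive error in $\cO(\delta\log\log n)$ with $\cO(\log^2 n)$ bits. For $\eps = 1$ we get a stretch in $\cO(\delta\log\log n)$ with only $\cO(\log n)$ bits. For bounded $\delta$, both match the lower bound of~\cite{GL}.

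\medskip
\noindent
\textbf{Organization of the paper.}
Sec.~\ref{prelim} collects the facts that we need about $\ell_1$ metrics and random samples. In Sec.~\ref{local}, we prove our main technical result, on estimating distances inside a ball. The three theorems above are derived from it in Sec.~\ref{schemes}. Some remaining questions are listed in Sec.~\ref{perspectives}.

\section{Preliminaries}\label{prelim}

In a metric space $(X,d)$, let $B_r(v) = \{u \in X : d(u,v) \le r\}$. A set is \emph{$r$-separated} if its distinct points are at distance more than $r$. If $Z$ is a maximal $r$-separated subset of $Q$, then every point of $Q$ is within distance $r$ of $Z$. We write $t_+ = \max\{t,0\}$. All the constants hidden in the asymptotic notations are absolute.

\medskip
\noindent
\textbf{$\ell_1$-pseudometrics.}
An \emph{$\ell_1$-pseudometric} on a finite set $X$ is a function $\rho(x,y) = \|\varphi(x)-\varphi(y)\|_1$, where $\varphi$ maps $X$ to some $L_1$ space. Nonnegative combinations of $\ell_1$-pseudometrics are again $\ell_1$-pseudometrics.

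\begin{mylemma}[see~\cite{DL} and~\cite{BDK}, respectively]\label{lem:l1}
The following hold.
\begin{enumerate}
\item\label{item:cuts} For every $\ell_1$-pseudometric $\rho$ on $X$, there are weights $c_A \ge 0$, for $A \subseteq X$, such that $\rho(x,y)$ is the sum of $c_A$ over the sets $A$ that separate $x$ from $y$.
\item\label{item:lp} If $1 \le p \le p' \le 2$, then every finite subset of $\ell_{p'}$ is isometric to a subset of $\ell_p$.
\end{enumerate}
\end{mylemma}

We use the following form of the one-bit sketches from~\cite{KOR}.

\begin{mylemma}\label{lem:signs}
For every $\ell_1$-pseudometric $\rho$ on $X$, there is a random function $\sigma : X \to \{-1,1\}$ such that $\E[\sigma(x)\sigma(y)] = e^{-\rho(x,y)}$ for all $x,y$. In particular, $\E[(\sigma(x)-\sigma(y))^2] \le 2\rho(x,y)$.
\end{mylemma}
\begin{proof}
Start from the constant function $1$. Independently for each set $A$ in Lemma~\ref{lem:l1}(\ref{item:cuts}), flip all the signs in $A$ with probability $(1-e^{-c_A})/2$. A set that separates $x$ from $y$ multiplies $\E[\sigma(x)\sigma(y)]$ by $e^{-c_A}$, and the other sets have no effect. Finally, $2-2e^{-t} \le 2t$ for all $t$.
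\end{proof}

\medskip
\noindent
\textbf{Random samples.}
Let $\Omega$ be a finite probability space. A \emph{sample} is a tuple $\omega = (\omega_1,\ldots,\omega_m) \in \Omega^m$. In a \emph{random sample}, the $\omega_j$ are drawn independently from $\Omega$. Throughout, $\xi_1,\ldots,\xi_m$ are independent uniform signs, independent of everything else.

\begin{mylemma}\label{lem:prob}
Let $\omega$ be a random sample, and let $\mathcal F$ be a uniformly bounded family of real functions on $\Omega$.
\begin{enumerate}
\item\label{item:sym} (Symmetrization; see Lemma $26.2$ in~\cite{SB}.)
\[ \E\sup_{F \in \mathcal F}\Big(\E F-\frac1m\sum_j F(\omega_j)\Big) \le 2\,\E\sup_{F \in \mathcal F}\frac1m\sum_j \xi_jF(\omega_j). \]
\item\label{item:contr} (Contraction; see Lemma $26.9$ in~\cite{SB}.) If $T \subseteq \mathbb R^m$ is bounded, and $\phi_1,\ldots,\phi_m : \mathbb R \to \mathbb R$ are $c$-Lipschitz, then $\E\sup_{t \in T}\sum_j\xi_j\phi_j(t_j) \le c\,\E\sup_{t \in T}\sum_j\xi_jt_j$.
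\item\label{item:mcd} (Bounded differences; see Theorem $6.2$ in~\cite{BLM}.) If changing one coordinate of $\omega$ changes $Z(\omega)$ by at most $c$, then $\Pr[Z > \E Z+t] \le \exp(-2t^2/(mc^2))$ for all $t > 0$.
\item\label{item:bern} (Maximal inequality; see Lemma $19.33$ in~\cite{vdV}.) Let $\mathcal F$ be finite, and let $H = \log(1+|\mathcal F|)$. If $\E F = 0$, $|F| \le 2$ and $\E F^2 \le V$ for all $F \in \mathcal F$, then
\[ \E\max_{F \in \mathcal F}\Big|\frac1m\sum_jF(\omega_j)\Big| = \cO\Big(\sqrt{VH/m}+H/m\Big). \]
\end{enumerate}
\end{mylemma}

\section{Estimating distances inside a ball}\label{local}

All our upper bounds follow from the next result. It involves two kinds of distances: an arbitrary metric $d$, which defines the balls, and some $\ell_1$-pseudometrics $\rho_i$, which are the quantities to be estimated.

\begin{mytheorem}\label{thm:local}
Let $(X,d)$ be a metric space with at most $n$ points, and let $0 < \eps \le 1$. For each $i \in \mathbb Z$, let $\rho_i$ be an $\ell_1$-pseudometric on $X$ such that $\rho_i \le d$. There exist binary words $w_i(v)$, for $i \in \mathbb Z$ and $v \in X$, with the following properties.
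\begin{enumerate}
\item\label{item:local-1} If $d(u,v) \le 2^i$, then $\rho_i(u,v)/2^i$ can be computed up to an additive error $\eps$ from $w_i(u)$, $w_i(v)$ and $\eps$ alone.
\item\label{item:local-2} For every $v$, and every set $J$ of $\Lambda+1$ consecutive integers, the sequence $(w_i(v))_{i \in J}$ can be encoded with $\cO(\eps^{-2}\log n+\log n\cdot\log(2+\Lambda/\log n))$ bits, for a decoder that knows $n$, $\eps$ and $\Lambda$.
\end{enumerate}
\end{mytheorem}

Proxies are introduced in Sec.~\ref{proxies}. They are used in Sec.~\ref{one-scale} to construct the words for one value of $i$, and the total length is bounded in Sec.~\ref{all-scales}.

\subsection{Using proxies}\label{proxies}

Let $Y$ be a nonempty finite family of functions from $\Omega$ to $[-2,2]$, and let $\widehat Y$ be the convex hull of $Y \cup -Y$. For a sample $\omega \in \Omega^m$, define
\[ R(\omega) = \E_\xi\max_{y \in Y}\Big|\frac1m\sum_j\xi_jy(\omega_j)\Big|, \qquad D(\omega) = \max_{F \in \widehat Y}\Big(\E|F|-\frac1m\sum_j|F(\omega_j)|\Big). \]
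We call $\eta(\omega) = D(\omega)+2R(\omega)$ the \emph{defect} of $\omega$ for $Y$. The next lemma shows that one sample of small defect serves \emph{every} bounded function $h$. This is what spares us a union bound over the points of a ball.

\begin{mylemma}\label{lem:proxy}
The following hold.
\begin{enumerate}
\item\label{item:proxy-1} For every sample $\omega$ and every $h : \Omega \to [-1,1]$, there is a vector $z \in \{-1,1\}^m$, called a \emph{proxy} of $h$, such that $\big|\E[hy]-\frac1m\sum_jz_jy(\omega_j)\big| \le \eta(\omega)$ for all $y \in Y$.
\item\label{item:proxy-2} For a random sample, $\E\eta \le 4\,\E R$, and $\Pr[\eta > \E\eta+t] \le \exp(-mt^2/50)$ for all $t > 0$.
\end{enumerate}
\end{mylemma}
\begin{proof}
We first look for a fractional proxy $\zeta \in [-1,1]^m$. The expression $\E[hF]-\frac1m\sum_j\zeta_jF(\omega_j)$ is affine in $\zeta$ and linear in $F$. Its maximum over $F \in \widehat Y$ is the largest absolute error of $\zeta$ over $Y$. By the minimax theorem,
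\[ \min_{\zeta}\max_{F \in \widehat Y}\Big(\E[hF]-\frac1m\sum_j\zeta_jF(\omega_j)\Big) = \max_{F \in \widehat Y}\Big(\E[hF]-\frac1m\sum_j|F(\omega_j)|\Big) \le D(\omega). \]
Fix a minimizer $\zeta$. Let $z_1,\ldots,z_m$ be independent signs with $\E z_j = \zeta_j$, and let $z'$ be an independent copy of $z$. By Jensen's inequality, and because the variables $z_j-z_j'$ are independent and symmetric,
\[ \E_z\max_{y \in Y}\Big|\frac1m\sum_j(z_j-\zeta_j)y(\omega_j)\Big| \le \E_{z,z'}\E_\xi\max_{y \in Y}\Big|\frac1m\sum_j\xi_j(z_j-z_j')y(\omega_j)\Big|. \]
The right-hand side is at most $2R(\omega)$. Indeed, for fixed $z,z'$, apply Lemma~\ref{lem:prob}(\ref{item:contr}) to the vectors $\pm(y(\omega_j))_j$ and to the $2$-Lipschitz maps $t \mapsto (z_j-z_j')t$. Hence, some outcome $z$ satisfies (\ref{item:proxy-1}).

Now, apply Lemma~\ref{lem:prob}(\ref{item:sym}) to $\{|F| : F \in \widehat Y\}$, and then Lemma~\ref{lem:prob}(\ref{item:contr}) to $t \mapsto |t|$. We get
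\[ \E D \le 2\,\E\max_{F \in \widehat Y}\frac1m\sum_j\xi_jF(\omega_j) = 2\,\E R. \]
So, $\E\eta \le 4\,\E R$. Changing one $\omega_j$ changes $D$ by at most $2/m$, and $R$ by at most $4/m$. The tail bound is Lemma~\ref{lem:prob}(\ref{item:mcd}) for $c = 10/m$.
\end{proof}

\subsection{Handling one scale}\label{one-scale}

In this part the scale is $1$, and $\eps = 4^{-S}$ for some integer $S \ge 1$. For $v \in X$ and $0 \le s \le S$, we measure the growth around $v$ by
\[ g_s(v) = \Big\lfloor\log\frac{|B_8(v)|}{|B_{4^{-s}}(v)|}\Big\rfloor. \]
For every integer $a \ge -S-1$, let
\[ K_a = \{v \in X : g_s(v) \le 2^{a+s} \text{ for all } 0 \le s \le S\}. \]
These sets increase with $a$, and $K_a = X$ for large $a$. Let $b(v)$ be the least $a \ge -S-1$ such that $v \in K_a$. Roughly, $v$ will pay $2^{b(v)}\eps^{-2}$ bits. Since the $g_s(v)$ are nonnegative integers that do not decrease with $s$, we have $b(v) = -S-1$ if and only if $g_S(v) = 0$.

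\begin{myproposition}\label{prop:one-scale}
Let $\rho \le d$ be an $\ell_1$-pseudometric. There is a randomized construction that almost surely gives each $v \in X$ an integer \emph{rank} $a(v) \ge b(v)$ and a word $w(v)$, such that:
\begin{enumerate}
\item\label{item:one-1} if $d(u,v) \le 1$, then $\rho(u,v)$ can be computed up to an additive error $\cO(\eps)$ from $w(u)$, $w(v)$ and $S$;
\item\label{item:one-2} the word $w(v)$ is empty if $a(v) = -S-1$, and otherwise it is nonempty, self-delimiting, and has $\cO(2^{a(v)}\eps^{-2})$ bits;
\item\label{item:one-3} if $b(v) < 0$, then $a(v) = b(v)$; and if $a \ge b(v) \ge 0$, then $\Pr[a(v) > a] \le \exp(-4\cdot2^a)$.
\end{enumerate}
\end{myproposition}
\begin{proof}
We begin with a packing bound for the sets $K_a$.

\begin{myclaim}\label{claim:packing}
Let $0 \le s \le S$, and let $Z \subseteq K_a$ be a nonempty $(2\cdot4^{-s})$-separated set of diameter at most $7$. Then $\log|Z| \le 2^{a+s+1}$. Furthermore, if $a+s < 0$, then $|Z| = 1$.
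\end{myclaim}
Let $x \in Z$ minimize $|B_{4^{-s}}(x)|$. The balls of radius $4^{-s}$ around the points of $Z$ are disjoint, and they lie in $B_8(x)$. Therefore, $|Z| \le |B_8(x)|/|B_{4^{-s}}(x)| < 2^{g_s(x)+1}$. If $a+s < 0$, then $g_s(x) = 0$, and so, $|Z| = 1$. Otherwise, $g_s(x)+1 \le 2^{a+s+1}$. $\diamond$

\medskip
\noindent
{\bf Nets and anchors.}
For each $a$, let $N_a$ be a maximal $2\eps$-separated subset of $K_a$. For $v \in K_a$, let $p_a(v) \in N_a$ be within distance $2\eps$ of $v$, and let $Q_a(v) = N_a \cap B_3(v)$.

Assume $a < 0$. By Claim~\ref{claim:packing} for $s = -a-1$, two points of $K_a$ at distance at most $7$ are in fact at distance at most $2\cdot4^{a+1} \le 2$. So, being at distance at most $7$ is an equivalence relation on $K_a$. We call its classes the \emph{$a$-clusters}. If $v$ is in the $a$-cluster $A$, then $Q_a(v) = N_a \cap A$. We choose one point of $N_a \cap A$ as the \emph{anchor} of $A$. For $a = -S-1$, the clusters have diameter at most $2\eps$, and so, $p_a(v)$ is the anchor.

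Let $\sigma$ be the random function given by Lemma~\ref{lem:signs} for $\rho$, and let $\Omega = \{-1,1\}^X$ carry its distribution. For $a \ge -S$ and $x \in N_a$, define a function on $\Omega$ by
\[ y_{a,x}(\sigma) = \begin{cases} \sigma(x) & \text{if } a \ge 0, \\ \sigma(x)-\sigma(c) & \text{if } a < 0, \text{ where $c$ is the anchor of the $a$-cluster of $x$.} \end{cases} \]
For $v \in K_a$, let $Y_a(v) = \{y_{a,x} : x \in Q_a(v)\}$. Finally, let $m_a = 2^a\eps^{-2} = 2^{a+4S}$.

\begin{myclaim}\label{claim:chaining}
There is an absolute constant $C_0$ such that, for $a \ge -S$ and $v \in K_a$, a random sample of size $m_a$ has expected defect at most $C_0\eps$ for $Y_a(v)$.
\end{myclaim}
By Lemma~\ref{lem:proxy}(\ref{item:proxy-2}), it suffices to prove that $\E R = \cO(\eps)$. Let $s_0 = \max\{0,-a-1\}$. For $s_0 \le s \le S$, let $Z_s$ be a maximal $(2\cdot4^{-s})$-separated subset of $Q_a(v)$. Then, $Z_S = Q_a(v)$. If $a < 0$, then we take for $Z_{s_0}$ the singleton formed by the anchor. As $Q_a(v)$ has diameter at most $6$, Claim~\ref{claim:packing} gives $\log|Z_s| \le 2^{a+s+1}$.

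For $x \in Q_a(v)$, let $x_s \in Z_s$ be within distance $2\cdot4^{-s}$ of $x$, with $x_S = x$. If $a < 0$, then
\[ y_{a,x}(\sigma) = \sum_{s=s_0+1}^{S}\big(\sigma(x_s)-\sigma(x_{s-1})\big). \]
If $a \ge 0$, then the same holds with one more term, $\sigma(x_0)$. We bound the contribution of each term to $\E R$ separately.

Fix $s > s_0$, and note that $a+s \ge 0$. Consider the functions $(\sigma,\xi) \mapsto \xi\cdot(\sigma(x_s)-\sigma(x_{s-1}))$ on $\Omega\times\{-1,1\}$, for $x \in Q_a(v)$. They are centered, and bounded by $2$. Since $d(x_s,x_{s-1}) \le 10\cdot4^{-s}$, their second moments are at most $20\cdot4^{-s}$ by Lemma~\ref{lem:signs}. There are at most $|Z_s||Z_{s-1}|$ of them. So, Lemma~\ref{lem:prob}(\ref{item:bern}) applies with $H = \cO(2^{a+s})$, and the contribution is
\[ \cO\Big(\sqrt{4^{-s}2^{a+s}/m_a}+2^{a+s}/m_a\Big) = \cO\big(2^{-s/2}\eps+2^s\eps^2\big). \]
As $2^S = \eps^{-1/2}$, these bounds sum to $\cO(\eps)$. If $a \ge 0$, then the term $\sigma(x_0)$ also contributes $\cO(\eps)$, by the same lemma with $V = 1$ and $H = \cO(2^a)$. $\diamond$

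\medskip
\noindent
{\bf Samples and ranks.}
For $-S \le a < 0$, the family $Y_a(v)$ depends only on the $a$-cluster of $v$. For each $a$-cluster, we fix a sample of size $m_a$ whose defect for this family is at most $C_0\eps$. It exists by Claim~\ref{claim:chaining}. If $b(v) < 0$, then we set $a(v) = b(v)$.

For each $a \ge 0$, we draw one random sample of size $m_a$, which is shared by all the points. If $b(v) \ge 0$, then $a(v)$ is the least $a \ge b(v)$ such that the sample drawn for $a$ has defect at most $(C_0+15)\eps$ for $Y_a(v)$. By Claim~\ref{claim:chaining} and Lemma~\ref{lem:proxy}(\ref{item:proxy-2}), a given $a \ge b(v)$ fails with probability at most $\exp(-225\cdot2^a/50)$. This proves (\ref{item:one-3}), and it shows that the ranks are almost surely finite.

In this way, each point $v$ of rank $a \ge -S$ has an associated sample $\omega^v \in \Omega^{m_a}$, whose defect for $Y_a(v)$ is at most $(C_0+15)\eps$.

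\medskip
\noindent
{\bf The words.}
For every point $u$ and every $a$, let $\pi_a(u)$ be some point of rank $a$ in $B_1(u)$, if there is one. If $a(u) = -S-1$, then $w(u)$ is empty. Otherwise, $w(u)$ consists of:
\begin{itemize}
\item the number $a(u)+S$, in unary;
\item the \emph{sketch} of $u$: the $m_a$ values $y_{a,p_a(u)}(\omega^u_j)$, for $a = a(u)$;
\item for each $a$ with $-S \le a \le a(u)$, a proxy $z^{u,a}$ of the function $\sigma \mapsto \sigma(u)$, for the family $Y_a(\pi_a(u))$ and the sample $\omega^{\pi_a(u)}$;
\item for each $a$ with $-S-1 \le a < 0$, the number $e^{-\rho(u,c)}$ rounded to a multiple $\beta^{u,a}$ of $\eps$, where $c$ is the anchor of the $a$-cluster of $\pi_a(u)$.
\end{itemize}
The fields for which $\pi_a(u)$ does not exist are filled arbitrarily. The sketch and the proxies take $\cO(m_{a(u)})$ bits, because the $m_a$ form a geometric sequence. The other fields take $\cO(a(u)+S+S^2)$ bits, which is also in $\cO(m_{a(u)})$ since $m_{a(u)} = 2^{a(u)+S}8^S$. The first field determines the lengths of all the others. This proves (\ref{item:one-2}).

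\medskip
\noindent
{\bf Correctness.}
Let $d(u,v) \le 1$. The decoder reads both ranks; by symmetry, assume $a := a(v) \le a(u)$. If both words are empty, then $u$ and $v$ are in the same $(-S-1)$-cluster. So, $\rho(u,v) \le 2\eps$, and the decoder returns $0$. Otherwise, $w(u)$ is nonempty. Let $x = p_a(v)$. From $w(u)$ and the sketch of $v$, the decoder computes
\[ \kappa = \beta^{u,a}+\frac1{m_a}\sum_{j=1}^{m_a}z^{u,a}_j\,y_{a,x}(\omega^v_j), \]
where the first term is omitted if $a \ge 0$, and the second term is omitted if $a = -S-1$.

\begin{myclaim}\label{claim:kappa}
$|\kappa-e^{-\rho(u,x)}| \le (C_0+16)\eps$.
\end{myclaim}
The point $v' = \pi_a(u)$ exists, because $v$ is a candidate. We have $d(v,v') \le 2$, and so, $d(x,v') \le 2+2\eps \le 3$. Hence, $x \in Q_a(v')$. If $a < 0$, then $v$, $v'$ and $x$ lie in the same $a$-cluster, with anchor $c$, and $\beta^{u,a}$ is within $\eps$ of $e^{-\rho(u,c)}$. If $a = -S-1$, then $x = c$, and we are done.

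Let $a \ge -S$. Then $\omega^v = \omega^{v'}$, since this sample is shared either by a cluster or by all the points. By Lemma~\ref{lem:proxy}(\ref{item:proxy-1}), the second term of $\kappa$ is within $(C_0+15)\eps$ of $\E[\sigma(u)y_{a,x}(\sigma)]$. By Lemma~\ref{lem:signs}, this expectation is $e^{-\rho(u,x)}$ if $a \ge 0$, and it is $e^{-\rho(u,x)}-e^{-\rho(u,c)}$ if $a < 0$. $\diamond$

\smallskip
\noindent
As $\rho(v,x) \le 2\eps$, the value $\kappa$ is within $(C_0+18)\eps$ of $e^{-\rho(u,v)} \in [1/e,1]$. The decoder replaces $\kappa$ by the closest number in $[1/e,1]$, and it returns $-\ln\kappa$. The error is at most $e(C_0+18)\eps$, which proves (\ref{item:one-1}).
\end{proof}

\subsection{Putting the scales together}\label{all-scales}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
After dividing $\eps$ by a bounded factor, we may assume that $\eps = 4^{-S}$ with $S \ge 1$, and that an error $\cO(\eps)$ is allowed. For each $i \in \mathbb Z$, we apply Proposition~\ref{prop:one-scale} to $d/2^i$ and $\rho_i/2^i$, with independent random choices. Let $w_i(v)$ be the resulting words. Then, (\ref{item:local-1}) holds.

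Fix a point $v$. We write $g_{s,i}$, $b_i$ and $a_i$ for the values of $g_s(v)$, $b(v)$ and $a(v)$ at scale $i$. Let $I = \{i : b_i \ge -S\}$. This is the set of the scales at which $w_i(v)$ is nonempty.

\begin{myclaim}\label{claim:telescope}
$\sum_{i \in I}2^{b_i} \le 20\log n$.
\end{myclaim}
For every $s$, the following sum telescopes:
\[ \sum_{i \in \mathbb Z}g_{s,i} \le \sum_{i \in \mathbb Z}\log\frac{|B_{2^{i+3}}(v)|}{|B_{2^{i-2s}}(v)|} \le (2s+3)\log n. \]
If $i \in I$, then the minimality of $b_i$ gives some $s$ such that $g_{s,i} > 2^{b_i-1+s}$. So, $2^{b_i} \le 2\sum_s2^{-s}g_{s,i}$. The claim follows from $\sum_{s \ge 0}2^{-s}(2s+3) = 10$. $\diamond$

\begin{myclaim}\label{claim:overshoot}
With probability at least $1-n^{-2}$, $\sum_{i \in I}2^{a_i} \le 20\log n+22\ln n$.
\end{myclaim}
Let $T_i = 2^{a_i}$ if $a_i > b_i$, and $T_i = 0$ otherwise. These variables are independent. We can have $T_i \ne 0$ only if $b_i \ge 0$, and by Claim~\ref{claim:telescope} there are at most $20\log n$ such scales. For each of them, Proposition~\ref{prop:one-scale}(\ref{item:one-3}) gives
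\[ \E e^{T_i} \le 1+\sum_{a \ge 0}\exp(2^{a+1}-4\cdot2^a) < 2. \]
Thus, $\E\exp(\sum_iT_i) \le n^{20}$. By Markov's inequality, $\sum_iT_i \le 22\ln n$ with probability at least $1-n^{-2}$. We conclude with $2^{a_i} \le 2^{b_i}+T_i$ and Claim~\ref{claim:telescope}. $\diamond$

\smallskip
\noindent
By a union bound, we can fix the random choices so that the inequality of Claim~\ref{claim:overshoot} holds for every $v$. Then, by Proposition~\ref{prop:one-scale}(\ref{item:one-2}), the words of each point have total length $\cO(\eps^{-2}\log n)$.

The nonempty words are self-delimiting, so it remains to encode the position of $I \cap J$ in $J$. Let $\ell = \lfloor\log n\rfloor$. For $1 \le t \le \ell$, let $\nu_t$ be the least integer $\nu$ such that $|B_{2^\nu}(v)| \ge 2^t$, or $+\infty$ if there is none. If $i \in I$, then $g_{S,i} \ge 1$, \textit{i.e.}, $|B_{2^{i+3}}(v)| \ge 2|B_{2^{i-2S}}(v)|$. It implies that
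\begin{equation}\label{eq:candidates}
i-2S < \nu_t \le i+3 \quad\text{for some } t.
\end{equation}
Replace each $\nu_t$ by the closest integer in $[\min J-2S,\max J+3]$. Then, (\ref{eq:candidates}) still holds for every $i \in I \cap J$. The sequence $(\nu_t-\min J)_t$ is nondecreasing, so it can be stored with
\[ \Big\lceil\log\binom{\Lambda+2S+3+\ell}{\ell}\Big\rceil = \cO\big(\ell\log(2+\Lambda/\ell)+S\ell\big) \]
bits. At most $(2S+3)\ell$ integers $i \in J$ satisfy (\ref{eq:candidates}). For each of them, one more bit tells whether $i \in I$. Since $S \le \eps^{-2}$, this proves (\ref{item:local-2}).
\end{proof}

\section{Labeling schemes}\label{schemes}

In all our schemes, a label starts with an identifier of $\lceil\log n\rceil$ bits. The decoder returns $0$ if the two identifiers are equal. So, we only consider pairs of distinct points.

\subsection{Euclidean and $\ell_p$ metrics}\label{euclid}

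\begin{proof}[Proof of Theorem~\ref{th:euclid}(\ref{item:euclid-ub})]
By Lemma~\ref{lem:l1}(\ref{item:lp}), $d$ is an $\ell_1$-pseudometric. We apply Theorem~\ref{thm:local} with $\rho_i = d$ for all $i$, and with error $\eps/8$. The label of $v$ encodes the words $w_i(v)$, for $0 \le i \le \lceil\log\Phi\rceil$.

The decoder starts with $i = \lceil\log\Phi\rceil$, and it maintains the invariant $d(u,v) \le 2^i$. At each step, it computes a value $t$ within $\eps/8$ of $d(u,v)/2^i$. If $t+\eps/8 \le 1/2$, then $d(u,v) \le 2^{i-1}$, and it decreases $i$ by one. Otherwise, $d(u,v)/2^i > 1/2-\eps/4 \ge 1/4$, and it returns $\tilde d = (t+\eps/8)2^i$. In this case,
\[ d(u,v) \le \tilde d \le d(u,v)+\eps2^i/4 \le (1+\eps)d(u,v). \]
Since $d(u,v) \ge 1$, the invariant ensures that $i$ never becomes negative.
\end{proof}

For the first term of the lower bound, we adapt the counting argument from~\cite{IW}. The second term was known for very large $\Phi$, even on the line~\cite{HM}. We obtain it for every $\Phi$ from the following result of Gavoille, Peleg, P\'erennes and Raz~\cite{GPPR}.

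\begin{mylemma}[see~\cite{GPPR}, and Lemma $2.3$ in~\cite{FGNW}]\label{lem:hM}
Let $h \ge 1$ and $M \ge 2$ be integers. Consider the rooted trees with nonnegative integer edge lengths and $2^h$ leaves, all at distance $hM$ from the root. Every labeling scheme that returns the exact distances between the leaves of these trees has length at least $\frac h2\log M$.
\end{mylemma}

\begin{proof}[Proof of Theorem~\ref{th:euclid}(\ref{item:euclid-lb})]
By Lemma~\ref{lem:l1}(\ref{item:lp}), it suffices to consider $p = 2$. Let $L$ be the length of a scheme of stretch $1+\eps$. Recall that $L \ge \log n-1$.

We first prove that $L = \Omega(\eps^{-2}\log n)$. We may assume $\eps \le 1/4$. Let $N = \lfloor n/2\rfloor$ and $t = \lfloor1/(16\eps^2)\rfloor$, and let $e_1,\ldots,e_{2N}$ be orthonormal. For any $t$-subsets $A_1,\ldots,A_N$ of $\{1,\ldots,N\}$, consider the points $e_1,\ldots,e_N$ and
\[ x_j = e_{N+j}+t^{-1/2}\sum_{i \in A_j}e_i \qquad (1 \le j \le N). \]
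Their nonzero distances lie in $[1,2]$. If $i \notin A_j$, then $\|x_j-e_i\|^2 = 3$. If $i \in A_j$, then $\|x_j-e_i\|^2 = 3-2/\sqrt t \le 3-8\eps$. As $(1+\eps)^2(3-8\eps) < 3$, the labels determine all the sets $A_j$. Therefore, $2N(L+1) \ge N\log\binom Nt \ge Nt\log(N/t)$. This gives the bound, because $t \le n^{0.98}/16$.

We now prove that $L = \Omega(\Gamma(n,\Phi))$. Let $h = \lfloor\log n\rfloor$ and $M = \lfloor(\log\Phi)/(2h)\rfloor$. If $M < 2$, then $\Gamma(n,\Phi) = \cO(\log n)$, and we are done. Otherwise, let $T$ be a tree as in Lemma~\ref{lem:hM}, and put any two distinct leaves $u,v$ at distance $2^{d_T(u,v)}$. All leaves have the same depth, so this is an ultrametric whose nonzero values are powers of $4$ in $[1,\Phi]$. Every finite ultrametric is isometric to a subset of $\ell_2$~\cite{TV}. An estimate of stretch at most $2$ determines $d_T(u,v)$. Hence, $L \ge \frac h2\log M = \Omega(\Gamma(n,\Phi))$.
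\end{proof}

\subsection{General graphs and metrics}\label{general}

For stretch $\cO(\log n)$, it would suffice to combine Theorem~\ref{th:euclid} with Bourgain's embedding~\cite{Bou}. To get the whole trade-off, we replace the $\ell_1$ norm with the average of the largest coordinates. We use its variational form, which is known as the conditional value-at-risk~\cite{RU}.

Let $k$ be an integer with $1 \le k \le \log n$, and let $q = n^{1/k} \ge 2$. Choose $j$ uniformly in $\{1,\ldots,k\}$, and then put each point of $X$ in a set $A$ independently with probability $q^{-j}$. Let $f(v) = d(v,A)$, with $f = 0$ if $A$ is empty. We define
\[ d^*(u,v) = \inf_{r \ge 0}\Big(r+8q\,\E\big[(|f(u)-f(v)|-r)_+\big]\Big). \]
The probability estimate in the next proof is that of~\cite{Bou,Mat}.

\begin{mylemma}\label{lem:dstar}
The function $d^*$ is a metric. For all $u,v \in X$, we have $d(u,v)/(2k) \le d^*(u,v) \le d(u,v)$, and $\E|f(u)-f(v)| \le d^*(u,v)$.
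\end{mylemma}
\begin{proof}
The triangle inequality follows from $(|t+t'|-r-r')_+ \le (|t|-r)_++(|t'|-r')_+$. As $f$ is $1$-Lipschitz, the choice $r = d(u,v)$ gives $d^* \le d$. The last inequality follows from $|t| \le r+(|t|-r)_+$.

It remains to bound $d^*(u,v)$ from below, for $u \ne v$. For $0 \le j \le k$, let $r_j$ be the least $r \in [0,d(u,v)/2]$ such that both $B_r(u)$ and $B_r(v)$ have at least $q^j$ points. If there is none, then let $r_j = d(u,v)/2$. Note that $0 = r_0 \le \cdots \le r_k = d(u,v)/2$. We show that, conditionally on $j$,
\begin{equation}\label{eq:bourgain}
\Pr\big[\,|f(u)-f(v)| \ge r_j-r_{j-1}\,\big] \ge 1/(8q).
\end{equation}
We may assume $r_{j-1} < r_j$. By the definition of $r_j$, and up to swapping $u$ and $v$, the set $U = \{x : d(u,x) < r_j\}$ has fewer than $q^j$ points. The ball $B_{r_{j-1}}(v)$ has at least $q^{j-1}$ points, and it is disjoint from $U$. The set $A$ avoids $U$ with probability at least $(1-q^{-j})^{q^j} \ge 1/4$. Independently, it meets $B_{r_{j-1}}(v)$ with probability at least $1-e^{-1/q} \ge 1/(2q)$. If both events occur, then $f(u) \ge r_j$ and $f(v) \le r_{j-1}$. This proves (\ref{eq:bourgain}). Consequently, for every $r \ge 0$,
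\[ r+8q\,\E\big[(|f(u)-f(v)|-r)_+\big] \ge r+\frac1k\sum_{j=1}^k(r_j-r_{j-1}-r)_+ \ge \frac{d(u,v)}{2k}. \qedhere \]
\end{proof}

In view of Sec.~\ref{hyperbolic}, we allow each point to have its own window of relevant distances.

\begin{myproposition}\label{prop:windows}
Let $(X,d)$ be any metric space with at most $n$ points, let $k$ be an integer with $1 \le k \le \log n$, let $\Phi \ge 1$, and let $\tau : X \to \mathbb R_{>0}$. There are labels of $\cO(n^{2/k}\log n+\Gamma(n,\Phi))$ bits with the following property. If $d(u,v)$ lies in both $[\tau(u),\Phi\tau(u)]$ and $[\tau(v),\Phi\tau(v)]$, then it can be estimated with stretch $16k$ from $\tau(u)$, $\tau(v)$ and the two labels.
\end{myproposition}
\begin{proof}
For $i \in \mathbb Z$, let
\[ \rho(u,v) = \E|f(u)-f(v)| \qquad\text{and}\qquad \rho_i'(u,v) = \E\min\{|f(u)-f(v)|,2^{i-3}\}. \]
Both are $\ell_1$-pseudometrics. For $\rho_i'$, this is because $\min\{|t-t'|,r\}$ is half the $L_1$ distance between the indicator functions of $[t,t+r]$ and $[t',t'+r]$. By Lemma~\ref{lem:dstar}, $\rho_i' \le \rho \le d^*$. We apply Theorem~\ref{thm:local} twice to $(X,d^*)$, with error $1/(128q)$: once for the constant sequence $\rho$, and once for the sequence $(\rho_i')_i$.

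Let $\Lambda = \lceil\log(2k\Phi)\rceil+1$, and let $J(v)$ be the set of $\Lambda+1$ consecutive integers that ends at $\lceil\log(\Phi\tau(v))\rceil$. Then, $\min J(v) \le \log(\tau(v)/(2k))$. The label of $v$ encodes its two words for every $i \in J(v)$. It has $\cO(q^2\log n+\Gamma(n,\Phi))$ bits.

The decoder starts with $i = \min\{\max J(u),\max J(v)\}$, and it maintains the invariant $d^*(u,v) \le 2^i$. This holds initially, because $d^* \le d$. Since $d^* \ge d/(2k)$, the invariant ensures that $i$ stays in $J(u) \cap J(v)$. At each step, the decoder estimates
\[ \psi = 8q\big(\rho(u,v)-\rho_i'(u,v)\big) = 8q\,\E\big[(|f(u)-f(v)|-2^{i-3})_+\big]. \]
The error is at most $16q\cdot2^i/(128q) = 2^{i-3}$. There are two cases.
\begin{itemize}
\item The estimate is at most $2^{i-2}$. Then $\psi \le 3\cdot2^{i-3}$, and so, $d^*(u,v) \le 2^{i-3}+\psi \le 2^{i-1}$. The decoder decreases $i$ by one.
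\item The estimate is more than $2^{i-2}$. Then $\psi > 2^{i-3}$. In the definition of $d^*(u,v)$, either $r > 2^{i-3}$ or the second term is at least $\psi$. So, $d^*(u,v) \ge 2^{i-3}$. The decoder returns $\tilde d = 2k\cdot2^i$.
\end{itemize}
By Lemma~\ref{lem:dstar}, $d(u,v) \le 2k\,d^*(u,v) \le \tilde d \le 16k\,d^*(u,v) \le 16k\,d(u,v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:general}]
For (\ref{item:general-ub}), apply Proposition~\ref{prop:windows} with $\tau = 1$, and with $k' = \min\{2k,\lfloor\log n\rfloor\}$ in place of $k$. The stretch is at most $32k$, and $n^{2/k'} \le \max\{n^{1/k},16\}$.

For (\ref{item:general-lb}), let $L$ be the length of a scheme of stretch $k$. As $L \ge \log n-1$, we may assume $n^{1/(2k)} \ge 8$. Let $\Delta = \lfloor n^{1/(2k)}\rfloor-3 \ge n^{1/(2k)}/2$. Fix a path on $n$ vertices, and two disjoint sets $U,U'$ of $N = \lfloor n/2\rfloor$ vertices each. Every $\Delta$-tuple of bijections from $U$ to $U'$ defines a graph, obtained by adding to the path an edge between each vertex of $U$ and each of its images. The degrees are at most $\Delta+2$. So, a ball of radius $k$ has at most $(\Delta+3)^k \le \sqrt n$ vertices.

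Suppose that two such graphs $G$ and $G'$ receive the same label at every vertex. For every edge $xy$ of $G'$ the decoder returns at most $k$, and so, $d_G(x,y) \le k$. Therefore, at most $(\sqrt n)^{N\Delta}$ tuples share the same labels. There are $(N!)^\Delta \ge (N/e)^{N\Delta}$ tuples, and at most $2^{(L+1)n}$ assignments of labels. Hence,
\[ (L+1)n \ge N\Delta\log\frac{N}{e\sqrt n}, \]
which gives $L = \Omega(\Delta\log n)$.
\end{proof}

\subsection{Hyperbolic graphs}\label{hyperbolic}

A graph is \emph{$\delta$-hyperbolic}~\cite{Gr} if, for any four vertices $u,v,x,y$, the two largest of the sums $d(u,v)+d(x,y)$, $d(u,x)+d(v,y)$ and $d(u,y)+d(v,x)$ differ by at most $2\delta$. We follow the two phases of~\cite{Duc}. A tree either gives a good enough estimate, or it confines one vertex to a ball of radius $\cO(\eps^{-1}\delta\log n)$ around the other. Inside this ball, we apply Proposition~\ref{prop:windows} to Gromov's visual metric. We need three known results.

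\begin{mylemma}[see~\cite{CDEHV,CDEHVX}]\label{lem:tree}
For $\delta \ge 1/2$, there is some $\lambda = \cO(\delta\log n)$ such that every $n$-vertex $\delta$-hyperbolic graph $G$ has an unweighted tree $T$ on the same vertices with $|d_T-d_G| \le \lambda$.
\end{mylemma}

\begin{mylemma}[see Theorem $1.4$ in~\cite{FGNW}]\label{lem:tree-labels}
For $0 < \eps \le 1/2$, the $n$-vertex trees have a labeling scheme of stretch $1+\eps$ and length $\cO(\log n\log(1/\eps))$.
\end{mylemma}

\begin{mylemma}[see~\cite{Fr}]\label{lem:frink}
Let $\theta : X \times X \to \mathbb R_{\ge 0}$ be symmetric, and zero exactly on the diagonal. If $\theta(u,x) \le 2\max\{\theta(u,v),\theta(v,x)\}$ for all $u,v,x$, then there is a metric $\theta'$ with $\theta/4 \le \theta' \le \theta$.
\end{mylemma}

\begin{proof}[Proof of Theorem~\ref{th:hyp}]
Fix a vertex $o$. Let $h(v) = d(o,v)$, and let $(u|v) = (h(u)+h(v)-d(u,v))/2$. The four-point condition for $o,u,v,x$ gives $(u|x) \ge \min\{(u|v),(v|x)\}-\delta$. So, Lemma~\ref{lem:frink} applies to the function defined by $\theta(u,v) = 2^{-(u|v)/\delta}$ for $u \ne v$, and $\theta(u,u) = 0$. Let $\theta'$ be the resulting metric.

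Let $T$ and $\lambda$ be as in Lemma~\ref{lem:tree}, and let $W = 12\lambda/\eps$. The label of $v$ contains:
\begin{itemize}
\item the number $h(v)$;
\item its label in $T$ for stretch $1+\eps/2$ (Lemma~\ref{lem:tree-labels});
\item its label from Proposition~\ref{prop:windows}, applied to $\theta'$ with $k = \lfloor\log n\rfloor$, $\Phi = 2^{W/\delta+2}$ and $\tau(v) = 2^{-h(v)/\delta-2}$.
\end{itemize}
As $\log\Phi = \cO(\eps^{-1}\log n)$, the length is $\cO(\log n\log(2/\eps))$.

The decoder first adds $\lambda$ to the estimate of $d_T(u,v)$. The result $d_1$ satisfies
\[ d(u,v) \le d_1 \le (1+\eps/2)d(u,v)+3\lambda. \]
Assume $d_1 > W$. Then $\frac32d(u,v) > W-3\lambda \ge 9\lambda/\eps$, and so, $3\lambda \le \eps d(u,v)/2$. In this case $d_1 \le (1+\eps)d(u,v)$, and the decoder returns $d_1$.

Otherwise, $d(u,v) \le W$. By the triangle inequality, $h(u)-W \le (u|v) \le h(u)$. Hence, $\theta'(u,v) \in [\tau(u),\Phi\tau(u)]$, and the same holds for $v$. Proposition~\ref{prop:windows} gives an estimate $\tilde\theta$ of $\theta'(u,v)$ such that $\theta(u,v) \le 4\tilde\theta \le 64\,\theta(u,v)\log n$. The decoder returns $\tilde d = h(u)+h(v)+2\delta\log(4\tilde\theta)$. Since $d(u,v) = h(u)+h(v)+2\delta\log\theta(u,v)$, we obtain $d(u,v) \le \tilde d \le d(u,v)+2\delta(\log\log n+6)$.
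\end{proof}

\section{Perspectives}\label{perspectives}

We determined, up to constant factors, the length of $(1+\eps)$-approximate distance labels for Euclidean and $\ell_1$ metrics when $\eps \ge n^{-0.49}$, and the best stretch for graphs at every length between $C\log n$ and $n$. The constant in the stretch is not settled. Can stretch $2k-1$ be achieved with $\cO(n^{1/k}\log n)$ bits?

Our results concern the length of the labels. The decoder essentially computes one or two inner products per scale. The encoder is given by a probabilistic argument in which each proxy comes from a linear program, and we have not analyzed its running time. An almost linear-time construction would be of interest.

Finally, our labels give distances but not paths. We do not know whether proxies can also be used for routing in general graphs with stretch $\cO(\log n)$ and tables of $\cO(\log n)$ bits in the worst case.

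\end{document}
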